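\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\Haus}{\mathscr H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title[Log-convex densities on $H^m_\C$]{The log-convex density theorem in the complex hyperbolic spaces $H^m_\C$, $m\geq3$}
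\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, for every radial log-convex density on the complex hyperbolic space $H^m_\C$ with $m\geq 3$, the geodesic balls centered at the base point minimize weighted perimeter among all sets of the same weighted volume, and we find all the minimizers. The competitors need not have any symmetry, and the density need not be smooth or strictly log-convex. The proof combines a second variation inequality with the sharp subcritical Sobolev inequality on the CR sphere at infinity.
\end{abstract}
\maketitle

\section{Introduction}
Let $M=H^m_\C$ be the complex hyperbolic space of real dimension $n=2m$, with sectional curvatures in $[-4,-1]$. Fix $o\in M$, let $r$ be the distance from $o$, and put $B_R=\{r<R\}$. A density $f$ is \emph{radially log-convex} if $f=e^{h(r)}$ for an even convex function $h:\R\to\R$. For a set $E$ of locally finite perimeter, with reduced boundary $\partial^*E$, we write
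\[
V_f(E)=\int_Ef\,d\Haus^n,\qquad P_f(E)=\int_{\partial^*E}f\,d\Haus^{n-1}.
\]
Sets that differ by a null set are identified. Our result is the following.

\begin{theorem}\label{thm:main}
Let $m\geq3$ and let $f$ be a radially log-convex density on $H^m_\C$. If $R>0$ and $V_f(E)=V_f(B_R)$, then
\[
P_f(E)\geq P_f(B_R).
\]
Equality holds if and only if $E=B_R$, or $E$ is a geodesic ball contained in $\{f=f(o)\}$.
\end{theorem}

The Euclidean statement was conjectured by K. Brakke, see \cite{RCBM}, and proved by G. R. Chambers \cite{Chambers}. I. McGillivray \cite{McG} treated the real hyperbolic plane. L. Silini \cite{Silini} treated $H^n_\R$ for smooth, strictly log-convex densities, and deduced that in the other rank one symmetric spaces of non-compact type, without density, balls are optimal among Hopf-symmetric sets. The proofs of Chambers and Silini use spherical symmetrization to reach an ordinary differential equation, and this tool is not available in $H^m_\C$. For related results in rotationally symmetric spaces see H. Li and B. Xu \cite{LiXu} and J. Bai and C. Xia \cite{BaiXia}.

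The unweighted problem in all rank one spaces of non-compact type, known as the Gromov--Ros conjecture, was recently settled by D. Kalaj \cite{Kalaj}. His second variation argument moves the pole to the geometric median of the minimizer, which cannot be done when a density fixes the pole. Theorem \ref{thm:main} carries the theorem of Chambers and Silini over to $H^m_\C$, $m\geq3$, and its case $f\equiv1$ is Kalaj's theorem for these spaces. We do not use \cite{Kalaj} in the proof.

\begin{remark}
Among smooth radial densities the hypothesis is optimal. A linear function $u$ of the angular variable is an eigenfunction on $\partial B_R$ with eigenvalue $|A|^2+\Ric(\nu,\nu)$, where $A$ is the shape operator and $\nu$ the unit normal. So the second variation along $u$ is $h''(R)\int u^2f$, and all centered balls can be minimizers only if $h$ is convex.
\end{remark}

We first reduce the problem to the densities $e^{cr}$, by a radial comparison map in the spirit of H. Bray and F. Morgan \cite{BM}. For these densities we prove a second order differential inequality for the isoperimetric profile, following the scheme of C. Bavard and P. Pansu \cite{BP}. It rests on Yano's formula \cite{Yano} for the field $J\nu$, on variations by rotations that are not isometries, and on integrations by parts of the kind used in \cite{BVV}. The differential inequality propagates information from large volumes to small ones, and at large volumes the problem becomes an inequality of R. Frank and E. Lieb \cite{FL}.

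We expect Theorem \ref{thm:main} to hold also in $H^2_\C$, in the quaternionic hyperbolic spaces and in the Cayley plane, but we do not prove this. See Section \ref{sec:other}.

\section{Preliminaries}
Throughout, $d=n-1\geq5$ and $p=n-2\geq4$.

\subsection{Polar coordinates}
Let $J$ be the complex structure, $N=\nabla r$, and let $\Sph$ be the unit sphere of $T_oM$, with uniform probability measure $d\omega$. A vector tangent to $\Sph$ at $\omega$ is \emph{horizontal} if it is orthogonal to $J\omega$. In polar coordinates $(r,\omega)$, horizontal lengths are multiplied by $\sinh r$ and the length of $J\omega$ by $\sinh r\cosh r$. The Ricci curvature is $-(n+2)$, and
\begin{equation}\label{eq:hess}
\nabla_WN=\coth r\,\bigl(W-\ip WN N\bigr)+\tanh r\,\ip W{JN}JN.
\end{equation}
Hence $\Delta r=H_0(r):=d\coth r+\tanh r$. This function decreases strictly to $n$, and $H_0-n\sim2pe^{-2r}$ at infinity.

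Given $E$, with outer normal $\nu$, let $\mu$ be the restriction of $f\Haus^{n-1}$ to $\partial^*E$, and set
\[
w=\ip N\nu,\quad z=1-w,\quad \eta=N-w\nu,\quad \xi=J\nu,\quad a=\ip\eta\xi,\quad \zeta=\eta-a\xi,\quad b=|\zeta|.
\]
Then $|a|$ and $b$ are the lengths of the components of $\nu$ along $JN$ and orthogonal to $\{N,JN\}$. Moreover
\begin{equation}\label{eq:basic}
|\eta|^2=a^2+b^2=2z-z^2,\qquad JN=J\zeta+w\xi-a\nu .
\end{equation}

\subsection{The sphere at infinity}
We write $\nabla_H$ for the horizontal gradient on $\Sph$ and $P_H(G)$ for the total variation of $\nabla_H1_G$. We need two known results.

\begin{theorem}[{Frank--Lieb \cite[Corollary 2.3]{FL}}]\label{thm:FL}
If $2<q<2n/(n-2)$ and $u,\nabla_Hu\in L^2(\Sph)$, then
\[
\frac{q-2}{p}\int|\nabla_Hu|^2\,d\omega+\int u^2\,d\omega\geq\Bigl(\int|u|^q\,d\omega\Bigr)^{2/q}.
\]
\end{theorem}

\begin{theorem}[See Garofalo--Nhieu \cite{GN}]\label{thm:GN}
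\emph{(i)} There is $c_0>0$ such that $P_H(G)\geq c_0|G|^{1-1/n}$ for all $G\subset\Sph$ of measure $|G|\leq1/2$.

\emph{(ii)} Let $u_i(y,\omega)$ be uniformly bounded functions on $\R\times\Sph$ such that the measures $\partial_yu_i$ and $\nabla_Hu_i$ are locally uniformly bounded. Then a subsequence converges in $L^1_{\rm loc}$.
\end{theorem}

\subsection{Reduction to exponential densities}
\begin{proposition}\label{prop:red}
It suffices to prove Theorem \ref{thm:main} for the densities $f_c=e^{cr}$, $c\geq0$.
\end{proposition}

\begin{proof}
Let $c$ be the right derivative of $h$ at $R$. After multiplying $f$ by a constant we have $h(R)=cR$, so $f\geq f_c$. Put $\mathsf p(r)=P_f(B_r)$ and $\mathsf p_c(r)=P_{f_c}(B_r)$. Define $T(r)=r$ for $r\leq R$, and
\[
\int_R^{T(r)}\mathsf p_c=\int_R^r\mathsf p\qquad\text{for }r\geq R.
\]
Then $T$ is $C^1$ and $T(r)\geq r$. For almost every $r>R$,
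\[
(\mathsf p-\mathsf p_c\circ T)'=\bigl(H_0(r)+h'(r)-H_0(T(r))-c\bigr)\mathsf p\geq0 .
\]
Therefore $T'=\mathsf p/(\mathsf p_c\circ T)\geq1$ on $[R,\infty)$, and all singular values of the differential of $\Psi(r,\omega)=(T(r),\omega)$ are at least $1$.

The weighted Jacobian $(f_c\circ\Psi)\det(d\Psi)/f$ equals $1$ outside $B_R$ and is at most $1$ inside. Weighted area is multiplied by this Jacobian times $|d\Psi^{-T}\nu|\leq1$. Thus $P_{f_c}(\Psi E)\leq P_f(E)$, while
\[
V_{f_c}(\Psi E)-V_{f_c}(B_R)=V_f(E\setminus B_R)-V_{f_c}(B_R\setminus E)\geq0 .
\]
Since $\mathsf p_c$ is strictly increasing, the theorem for $f_c$ gives $P_f(E)\geq\mathsf p_c(R)=P_f(B_R)$.

Suppose that equality holds. If $c>0$, then $\Psi E=B_R$, and so $E=B_R$. If $c=0$, then $\Psi E$ is a ball of radius $R$. In this case $\Psi$ is the identity on the convex set $\{f=f(o)\}$, and outside this set all its singular values exceed $1$. Equality forces $\partial^*E$ to lie in this set, so $E=\Psi E$ is a ball contained in it. The converse is clear.
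\end{proof}

From now on $f=e^{cr}$. Put $V(r)=V_f(B_r)$, $P(r)=P_f(B_r)$ and $H=P'/P=H_0+c$. The weighted volume element is $P(r)\,dr\,d\omega$. The profile $I$ of centered balls is defined by $I(V(r))=P(r)$, and at $v=V(r)$ it satisfies
\[
I'=H(r),\qquad II''=H'(r)<0 .
\]

\subsection{Qualitative properties of the minimizers}
The first lemma prevents loss of volume at infinity.

\begin{lemma}\label{lem:tail}
If $V_f(E)<\infty$ and $P(r_0)\geq2P_f(E)$, then
\[
V_f(E\setminus B_{r_0})\leq Ce^{-cr_0/n}P_f(E)^{1/n}\int b\,d\mu,
\]
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $E_r\subset\Sph$ be the slice of $E$ at distance $r$. The divergence theorem for $fN$ on $E\setminus B_r$ gives $P(r)|E_r|\leq P_f(E)$ for almost every $r$. In particular $|E_r|\leq1/2$ for $r\geq r_0$. Slicing and Theorem \ref{thm:GN}(i) give
\[
\int b\,d\mu=\int_0^\infty\frac{P(r)}{\sinh r}P_H(E_r)\,dr\geq c_0\int_{r_0}^\infty\frac{P(r)^{1/n}}{P_f(E)^{1/n}\sinh r}\,P(r)|E_r|\,dr .
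\]
Finally, $P(r)^{1/n}\geq C^{-1}e^{cr/n}\sinh r$.
\end{proof}

\begin{definition}
Let $\Phi:[0,\infty)\to\R$ be continuous. A set $E$ with finite perimeter $P_f(E)$ and volume $v=V_f(E)\in(0,\infty)$ is a \emph{$\Phi$-minimizer} if it minimizes $P_f-\Phi\circ V_f$ among sets of finite volume, and $\Phi$ is $C^2$ near $v$.
\end{definition}

A $\Phi$-minimizer is isoperimetric, and $f$ is smooth away from $o$. By the regularity theory \cite{Morgan}, after removing from $\partial E$ a closed set $\mathcal S\ni o$ of Hausdorff dimension at most $\max(n-8,0)$, we are left with a smooth hypersurface $\Sigma$ carrying $\mu$. Removing small balls from $E$ shows that
\begin{equation}\label{eq:density}
\mu(B(x,\epsilon))\leq C\epsilon^{d}
\end{equation}
for small $\epsilon$, locally uniformly in $x\in M$. In particular $\coth r\in L^1(\mu)$. Since $\dim\mathcal S<d-2$ and $\mu$ is finite, the covering argument of \cite{SZ} and a radial cutoff yield $\chi_i\in C_c^\infty(\Sigma)$ with $0\leq\chi_i\leq1$, $\chi_i\to1$ almost everywhere, and $\int|\nabla\chi_i|^2d\mu\to0$. Consequently, for a smooth tangent field $W$ on $\Sigma$ and $\dv_fW:=\dv_\Sigma W+c\ip W\eta$,
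\begin{equation}\label{eq:div}
\int\dv_fW\,d\mu=0\qquad\text{if }W\in L^2(\mu)\text{ and }\dv_fW\in L^1(\mu).
\end{equation}

Let $A=\nabla\nu$ and $\ell=\nabla^2r(\nu,\nu)=|\eta|^2\coth r+a^2\tanh r$. The first and second variation formulas \cite{RCBM} give
\begin{equation}\label{eq:first}
\tr A+cw=\Phi'(v)
\end{equation}
and, for $u\in C_c^\infty(\Sigma)$,
\[
\int\Bigl(|\nabla u|^2-\bigl(|A|^2-(n+2)-c\ell\bigr)u^2\Bigr)d\mu\geq\Phi''(v)\Bigl(\int u\,d\mu\Bigr)^2 .
\]
Taking $u=\chi_i$ and using Fatou's lemma, we find that $A\in L^2(\mu)$ and
\begin{equation}\label{eq:second}
\int\bigl(|A|^2-(n+2)-c\ell\bigr)d\mu\leq-\Phi''(v)P_f(E)^2 .
\end{equation}

\section{The proof}
The theorem follows from two lemmas, proved in Sections \ref{sec:rig} and \ref{sec:large}.

\begin{lemma}[The rigidity lemma]\label{lem:rig}
Let $E$ be a $\Phi$-minimizer of volume $v$. Suppose that, for some $R>0$,
\[
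\Phi'(v)=H(R),\qquad\Phi''(v)P_f(E)\geq H'(R).
\]
If $c>0$, then $E=B_R$. If $c=0$, then $\partial^*E$ is, up to a null set, a union of geodesic spheres of radius $R$.
\end{lemma}

Put $Q=n+c$ and $I_*(v)=I(v)-Qv$. As $R\to\infty$ we have $V(R)\sim P(R)/Q\sim Ce^{QR}$ and
\begin{equation}\label{eq:asym}
I_*(V(R))=\int_0^R(H_0-n)P\,dr\sim\frac{2p}{Q-2}P(R)e^{-2R}.
\end{equation}
So $I_*(v)$ is asymptotic to a positive multiple of $v^{1-2/Q}$.

\begin{lemma}[The large volume lemma]\label{lem:large}
Let $c>0$. If the sets $E_i$ have finite volumes $v_i\to\infty$, then
\[
\liminf_{i\to\infty}\frac{P_f(E_i)-Qv_i}{I_*(v_i)}\geq1 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:red} we may take $f=e^{cr}$. Suppose first that $c>0$. Fix $\sigma>1$ and $v_0>0$, and let
\[
\Phi(v)=\sigma^{-1}I\bigl(\sigma(v-v_0)_+\bigr).
\]
We claim that $P_f\geq\Phi\circ V_f$ on sets of finite volume. Suppose not. Since $\Phi(v)-Qv\sim\sigma^{-2/Q}I_*(v)$, Lemma \ref{lem:large} shows that the sets with $P_f<\Phi\circ V_f$ have bounded volume, hence also bounded perimeter. A minimizing sequence for $P_f-\Phi\circ V_f$ therefore subconverges in $L^1_{\rm loc}$, and by Lemma \ref{lem:tail} the volumes converge. The limit $E$ is a minimizer with $P_f(E)<\Phi(v)$, where $v=V_f(E)$. In particular $v>v_0$.

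Define $R$ by $V(R)=\sigma(v-v_0)$. Then $\Phi'(v)=H(R)$ and $\Phi(v)\Phi''(v)=H'(R)<0$, so Lemma \ref{lem:rig} applies. It gives $P_f(E)=P(R)=\sigma\Phi(v)>\Phi(v)$, a contradiction. This proves the claim. Letting $\sigma\downarrow1$ and $v_0\downarrow0$, we obtain $P_f\geq I\circ V_f$.

For $c=0$ the same inequality follows for bounded sets by letting $c\downarrow0$. It extends to all sets of finite volume because intersecting with a centered ball does not increase the perimeter.

If equality holds for $E$, then $E$ is an $I$-minimizer and Lemma \ref{lem:rig} applies with $\Phi=I$. For $c>0$ we get $E=B_R$. For $c=0$ the identity $P_f(E)=P(R)$ leaves room for only one sphere, so $E$ is a ball.
\end{proof}

\subsection{Proof of the rigidity lemma}\label{sec:rig}
Set
\[
t=\tanh R,\qquad\kappa=1/t,\qquad\theta=t^2,\qquad\tau=1-\theta,\qquad\rho=\tanh r .
\]
We compare $A$ with $A_0=\kappa\,\mathrm{Id}+t\,\xi\otimes\xi$, the shape operator of a geodesic sphere of radius $R$. Write
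\[
D=A-A_0,\qquad\delta=D(\xi,\xi),\qquad\beta=D\xi-\delta\xi .
\]
Let $D_+$ and $D_-$ be the parts of the restriction of $D$ to $\xi^\perp\subset T\Sigma$ that commute and anticommute with $J$. Thus $|D|^2=\delta^2+2|\beta|^2+|D_+|^2+|D_-|^2$.

We have $\tr A_0=H_0(R)$ and $|A_0|^2-(n+2)=-H'(R)$. So \eqref{eq:first}, \eqref{eq:second} and the hypotheses give $\tr D=cz$ and
\begin{equation}\label{eq:start}
\int\bigl(|D|^2+2t\delta+2c\kappa z-c\ell\bigr)d\mu\leq0 .
\end{equation}
We will add divergences to this integrand, and subtract a function with nonnegative integral, so as to make it pointwise nonnegative.

\begin{lemma}\label{lem:ids}
On $\Sigma$ we have
\begin{align*}
\dv_f(J\beta)&=(d\kappa-t)\delta-c(\kappa-t)z+cz\delta-c\ip\beta{J\zeta}-\delta^2-|\beta|^2-|D_+|^2+|D_-|^2,\\
\dv_f(aJ\zeta)&=(\rho w-\kappa)b^2+(p\kappa+cz)a^2-D(J\zeta,J\zeta)-w\ip\beta{J\zeta}-a^2\delta-a\ip\beta\zeta,\\
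\dv_f\eta&=H_0(r)-wH_0(R)-\ell+cz,\\
\ip{\nabla z}\eta&=w\ell-\kappa|\eta|^2-ta^2-D(\eta,\eta).
\end{align*}
\end{lemma}

\begin{proof}
Let $\phi W$ be the tangential part of $JW$. Since $J$ is parallel, on $\Sigma$ we have
\[
\nabla_W\xi=\phi AW,\qquad(\nabla_W\phi)W'=\ip{W'}\xi AW-\ip{AW}{W'}\xi .
\]
Hence $\dv\xi=0$ and $\nabla_\xi\xi=J\beta$. Yano's formula then reads $\dv(J\beta)=\Ric^\Sigma(\xi,\xi)+\tr(\phi A\phi A)$. By the Gauss equation and $\tr D=cz$,
\begin{align*}
\Ric^\Sigma(\xi,\xi)&=-p+(p\kappa+cz-\delta)(\kappa+t+\delta)-|\beta|^2,\\
\tr(\phi A\phi A)&=-p\kappa^2-2\kappa(cz-\delta)-|D_+|^2+|D_-|^2 .
\end{align*}
Adding $c\ip{J\beta}\eta=-c\ip\beta{J\zeta}$ gives the first identity.

Next, $J\zeta=\phi\eta$ is orthogonal to $\eta$, and $\nabla\eta$ is symmetric. So
\[
\dv_f(J\zeta)=a\tr A-A(\xi,\eta)=(p\kappa+cz-\delta)a-\ip\beta\zeta .
\]
By \eqref{eq:hess} and \eqref{eq:basic},
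\[
\ip{\nabla a}{J\zeta}=\nabla^2r(J\zeta,\xi)-\ip{JN}{AJ\zeta}=(\rho w-\kappa)b^2-D(J\zeta,J\zeta)-w\ip\beta{J\zeta}.
\]
This gives the second identity. The last two follow from $\dv\eta=H_0(r)-\ell-w\tr A$ and $\ip{\nabla w}\eta=A(\eta,\eta)-w\ell$.
\end{proof}

The next lemma comes from rotations of $\Sph$ that do not preserve the Hopf fibration.

\begin{lemma}[Twisting lemma]\label{lem:twist}
For every $\psi\in C_c^\infty((0,\infty))$ we have $\int\W\,d\mu\geq0$, where
\[
\W=\psi(r)^2\bigl(pa^2-(1-\rho^2)b^2\bigr)+\tfrac14\bigl(\psi'-\psi/\rho\bigr)^2b^2|\eta|^2 .
\]
\end{lemma}

\begin{proof}
Let $\Omega$ run over an orthonormal basis of the skew-symmetric endomorphisms of $T_oM$ that anticommute with $J$. We use the norm of $\Lambda^2T_oM$. The projection of $\omega\wedge\alpha$ onto this space is $\frac12(\omega\wedge\alpha-J\omega\wedge J\alpha)$. Therefore, with a subscript $H$ denoting the horizontal part at $\omega\in\Sph$,
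\begin{equation}\label{eq:sums}
\sum_\Omega\ip\alpha{\Omega\omega}\ip{\alpha'}{\Omega\omega}=\tfrac12\ip{\alpha_H}{\alpha'_H},\qquad\sum_\Omega\Omega^2=-\tfrac p2\,\mathrm{Id}.
\end{equation}

Let $\varphi=\psi/\sinh r$. The diffeomorphism $(r,\omega)\mapsto(r,e^{\epsilon\varphi(r)\Omega}\omega)$ preserves $f$ and the Riemannian volume. It therefore multiplies area by the length of the transported conormal. Write the conormal as $w\,dr+\ip\alpha{d\omega}$ with $\alpha\perp\omega$. The square of that length is
\[
G(\epsilon)=\bigl(w-\epsilon\varphi'\ip\alpha{\Omega\omega}\bigr)^2+\frac{|\alpha|^2}{\sinh^2r}-\frac{y(\epsilon)^2}{\cosh^2r},\qquad y(\epsilon)=\ip\alpha{e^{-2\epsilon\varphi\Omega}J\omega}.
\]
At $\epsilon=0$ we have $G=1$ and $y'=-2\varphi\ip{J\alpha}{\Omega\omega}$. By \eqref{eq:sums},
\[
\sum y'^2=2\varphi^2|\alpha_H|^2,\qquad\sum y'\ip\alpha{\Omega\omega}=0,\qquad\sum y''=-2p\varphi^2y .
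\]
Also $|\alpha_H|=b\sinh r$ and $|y|=|a|\sinh r\cosh r$. Using $(\sqrt G)''=\frac12G''-\frac14G'^2$, we get
\[
\sum_\Omega(\sqrt G)''(0)=2\W-2\psi^2\rho^2a^2b^2 .
\]
The left side has nonnegative integral because $E$ is isoperimetric.
\end{proof}

We now choose the multipliers. Define the constants
\[
\gamma=\frac{2\theta}{p+\tau}=\frac{2t}{d\kappa-t},\qquad g_0=\frac{2-\gamma\tau}{d+2-\theta-\gamma\tau},\qquad K=1-g_0,\qquad k=1+\frac K2 .
\]
They satisfy
\begin{equation}\label{eq:g0}
g_0(d+2-\theta)=2-\gamma\tau K,\qquad g_0(d+2-3\theta)=2\tau+\gamma pK,
\end{equation}
and
\begin{equation}\label{eq:ranges}
0<\gamma\leq\frac{2\theta}p\leq\frac\theta2,\qquad\frac2{d+2}\leq g_0\leq\frac13 .
\end{equation}
Indeed, the first identity in \eqref{eq:g0} restates the definition of $g_0$ and gives $g_0\leq2/(d+1)$. The second follows from the first and $\gamma(p+\tau)=2\theta$. The lower bound on $g_0$ is equivalent to $d\tau\leq p+\tau$.

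Define also the functions
\[
s=\rho/t,\qquad x=t\rho=\theta s\in(0,t),\qquad g=g_0(1+\theta-x),\qquad\psi=s(1-k\log s)_+,
\]
together with $\Gamma=z+z^2/4$ and $\Gamma'=1+z/2$. Lemma \ref{lem:twist} extends to this $\psi$ by cutting off and mollifying. Indeed, $|\psi'|+\psi/\rho\leq C(1+|\log\rho|)$, the measure $\mu$ is finite and satisfies \eqref{eq:density}, and $\eta=0$ almost everywhere on the level set of $r$ where $\psi$ has a corner. Consider
\[
\T=|D|^2+2t\delta+2c\kappa z-c\ell+\dv_f\bigl(-\gamma J\beta+c\gamma aJ\zeta+cg\Gamma\eta\bigr)-\tfrac12c\kappa\gamma\,\W .
\]
By \eqref{eq:div}, \eqref{eq:start} and Lemma \ref{lem:twist},
\begin{equation}\label{eq:Tneg}
\int\T\,d\mu\leq0 .
\end{equation}
Substituting Lemma \ref{lem:ids}, we see that the term $2t\delta$ cancels and that $\T=c\kappa\T_1+\T_2$. Here, with $L=t\ell=|\eta|^2/s+xa^2$,
\begin{align*}
\T_1={}&2z-L+\gamma\bigl(\tau z+(xw-1)b^2+pa^2\bigr)-\tfrac\gamma2\W-g_0(\theta-x^2)\Gamma|\eta|^2\\
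&+g\Gamma\bigl(d/s+x-(d+\theta)w-L\bigr)+g\Gamma'\bigl(wL-|\eta|^2-\theta a^2\bigr),\\
\T_2={}&(1+\gamma)(\delta^2+|D_+|^2)+(2+\gamma)|\beta|^2+(1-\gamma)|D_-|^2+c^2z(\gamma a^2+g\Gamma)\\
&-c\bigl(\gamma z+(\gamma+g\Gamma')a^2\bigr)\delta-c\ip\beta{(\gamma+2g\Gamma')a\zeta-\gamma zJ\zeta}\\
&-c(g\Gamma'+\gamma)D_+(\zeta,\zeta)-c(g\Gamma'-\gamma)D_-(\zeta,\zeta).
\end{align*}

\begin{lemma}\label{lem:T1}
$\T_1\geq0$.
\end{lemma}

\begin{proof}
Put $X=1/s-1$, $Y=x-\theta$ and $\lambda=t(\psi/\rho-\psi')$. Using $2z=|\eta|^2+z^2$ and $\Gamma=\frac12|\eta|^2+\frac34z^2$, we write $\T_1=\Xi_aa^2+\Xi_bb^2+\mathcal R$, where
\begin{align*}
\Xi_a={}&-X-Y-\tfrac{\gamma p}2(\psi^2-1)+\tfrac g2\bigl((d+2)X+3Y\bigr),\\
\Xi_b={}&-X-\tfrac{\gamma\theta}2(s-1)^2+\tfrac\gamma2(\psi^2-1)(1-\rho^2)+\tfrac g2\bigl((d+2)X+Y\bigr),\\
\mathcal R={}&\bigl(1+\tfrac{\gamma\tau}2\bigr)z^2-\gamma xzb^2-\frac{\lambda^2b^2|\eta|^2}{4(p+\tau)}-g_0(\theta-x^2)\Gamma|\eta|^2\\
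&+g\Bigl(\tfrac34z^2\bigl(\tfrac ds+x\bigr)+\tfrac{d+\theta}4z^2(1+z)-\tfrac z2\bigl(|\eta|^2+\theta a^2\bigr)-\tfrac34z(2+z)L\Bigr).
\end{align*}
We show that $\Xi_a$, $\Xi_b$ and $\mathcal R$ are nonnegative. Note that $\frac23\leq K\leq1$ and $1<k\leq\frac32$.

\emph{Step 1: bounds for $\psi$.} Let $U=(s-1)^2/s=X+s-1$. We claim that
\begin{equation}\label{eq:psi}
1+KX-\tfrac72U\leq\psi^2\leq1+KX .
\end{equation}
The upper bound is clear where $\psi=0$. Elsewhere $s<e<4$, and concavity gives $\psi\leq1-\frac K2(s-1)$. Hence $\psi^2\leq1-K(s-1)+KU=1+KX$.

For the lower bound, Taylor's formula gives $s\log s\leq s-1+\frac12\max(1,s)U$. So
\[
\psi^2\geq2s(1-k\log s)-1\geq1+KX-\bigl(K+k\max(1,s)\bigr)U .
\]
This suffices for $s\leq\frac53$. For $s\geq\frac53$ the left side of \eqref{eq:psi} is at most $1-\frac4{15}-\frac{14}{15}<0$.

\emph{Step 2: the coefficients $\Xi_a$ and $\Xi_b$.} We have
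\begin{gather*}
Y=\theta(U-X),\qquad gX=g_0(X+\theta U),\qquad gY=g_0\theta\bigl((1-x)U-X\bigr),\\
\theta(s-1)^2=xU,\qquad(1-\rho^2)X=\tau X+(x+\theta)U .
\end{gather*}
Insert these identities and \eqref{eq:psi}. The multiples of $X$ cancel by \eqref{eq:g0}, and \eqref{eq:ranges} gives
\begin{align*}
\Xi_a&\geq\theta U\Bigl(\tfrac{(d+2)g_0}2-1+\tfrac32g_0(1-x)\Bigr)\geq0,\\
\Xi_b&\geq\theta U\Bigl(\tfrac{(d+2)g_0}2+\tfrac12g_0(1-x)\Bigr)-\tfrac\gamma2U\Bigl(g_0x-K\theta+\tfrac72(1-\rho^2)\Bigr)
\geq\theta U\Bigl(1-\tfrac14\cdot\tfrac{23}6\Bigr)\geq0 .
\end{align*}

\emph{Step 3: a bound for $\lambda$.} Where $\psi>0$, we have $\lambda=k(1-\rho^2)+\rho^2(1-k\log s)\geq0$. Using $-\log s\leq1/s-1$, then $\rho\geq x$ and $k\leq\frac32$, we find
\[
\lambda\leq k(1+x)-(2k-1)\rho^2\leq\tfrac32+\tfrac32x-2x^2\leq2-\tfrac23x^2 .
\]
Therefore $\lambda^2\leq4\bigl(1-\frac59x^2\bigr)$ wherever $\lambda$ is defined.

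\emph{Step 4: the remainder.} We may assume $z>0$. Write $a^2=\alpha|\eta|^2$ with $\alpha\in[0,1]$. We use
\[
|\eta|^2\leq2z,\qquad(2+z)|\eta|^2\leq4z,\qquad\Gamma|\eta|^2\leq2z^2,
\]
together with $d-4\geq1$ and $1/s=\theta/x$. They give
\begin{align*}
\frac{\mathcal R}{z^2}\geq{}&1-(1-\alpha)\frac4p\Bigl(\theta x+1-\frac59x^2\Bigr)-2g_0(\theta-x^2)\\
&+g\Bigl(\frac14+\frac{3\theta}{4x}+\Bigl(\frac14-\alpha\Bigr)(3x+\theta)\Bigr).
\end{align*}
The right side is affine in $\alpha$, so it is enough to check $\alpha=1$ and $\alpha=0$.

For $\alpha=1$, since $\theta/x\geq\theta$, the right side is at least
\[
1-g_0\Bigl[(1+\theta-x)\frac{9x-1}4+2(\theta-x^2)\Bigr].
\]
The square bracket is at most $2$ if $x\leq\frac19$, and otherwise at most $\frac32+\frac{19}4x-\frac{17}4x^2<3$. As $g_0\leq\frac13$, this case is done.

For $\alpha=0$, since $\theta/x+x\geq2\sqrt\theta\geq2\theta$, the last two terms add up to at least
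\[
g_0\Bigl((1+\theta-x)\frac{1+7\theta}4-2(\theta-x^2)\Bigr)\geq g_0\Bigl(2x^2+\frac74\theta(\theta-x)\Bigr)\geq0 .
\]
Now $1\geq\frac4p$ and $g_0\geq\frac2{p+3}\geq\frac4p\cdot\frac27$. So the right side is at least
\[
\frac4p\Bigl(\Bigl(\frac47+\frac59\Bigr)x^2-\frac32\theta x+\frac12\theta^2\Bigr)\geq\frac2p\Bigl(\theta-\frac32x\Bigr)^2\geq0,
\]
because $\frac47+\frac59\geq\frac98$.
\end{proof}

\begin{lemma}\label{lem:T2}
If $cz>0$, then $\T_2>0$. If $cz=0$, then $\T_2\geq\frac12|D|^2$.
\end{lemma}

\begin{proof}
The second assertion holds because $\gamma\leq\frac12$. Assume $cz>0$. We have $g\leq2g_0\leq\frac23$. Since $x\leq(1+\theta)/2$, identity \eqref{eq:g0} gives
\[
g\geq\frac{1+\theta}2\cdot\frac{2-\gamma\tau}{p+2+\tau}\geq\frac{2\theta}{p+2+\tau}\geq\frac23\gamma .
\]
So $(\gamma,g)\neq(0,0)$ lies in the quadrilateral with vertices $(0,0)$, $(0,\frac23)$, $(\frac12,\frac13)$, $(\frac12,\frac23)$. With all other quantities fixed, $\T_2$ is an affine function of $(\gamma,g)$, equal to $|D|^2$ at $(0,0)$. It is thus enough to prove $\T_2>0$ at the other three vertices.

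We have $|D_\pm(\zeta,\zeta)|\leq|D_\pm|b^2/\sqrt2$. Completing the squares in $\delta$, $D_+$, $\beta$ and $D_-$ yields
\begin{align*}
\frac{\T_2}{c^2}\geq{}&z(\gamma a^2+g\Gamma)-\frac{\bigl(\gamma z+(\gamma+g\Gamma')a^2\bigr)^2+\frac12(\gamma+g\Gamma')^2b^4}{4(1+\gamma)}\\
&-\frac{\bigl(\gamma^2z^2+(\gamma+2g\Gamma')^2a^2\bigr)b^2}{4(2+\gamma)}-\frac{(\gamma-g\Gamma')^2b^4}{8(1-\gamma)} .
\end{align*}
Note that $\Gamma'|\eta|^2\leq2z$. At $(0,\frac23)$ the right side is $gz\Gamma-\frac14(g\Gamma'|\eta|^2)^2\geq(g-g^2)z^2>0$.

Now let $\gamma=\frac12$ and $g\in\{\frac13,\frac23\}$. Put
\[
\mathsf a=\Gamma'a^2/z,\qquad\mathsf b=\Gamma'b^2/z,\qquad j=\frac1{2\Gamma'}\in\Bigl[\frac14,\frac12\Bigr],
\]
so that $\mathsf a+\mathsf b\leq2$. The term $z^2b^2/40$ is absorbed by $gz^3/4$, and we are left with
\[
\frac{\T_2}{c^2z^2}\geq g-\frac1{24}+\frac{5j-g}6\,\mathsf a-\bigl(q_1\mathsf a^2+q_2\mathsf a\mathsf b+q_3\mathsf b^2\bigr),
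\]
where $q_1=(j+g)^2/6$, $q_2=(j+2g)^2/10$ and $q_3=(j^2-jg+g^2)/3$. Both
\[
q_1-q_3=\frac{4jg-j^2-g^2}6\qquad\text{and}\qquad q_2-2q_3=\frac{32jg-17j^2-8g^2}{30}
\]
are at most $jg/3$. Hence the quadratic form is at most $4q_3+\frac23jg\,\mathsf a$, and
\[
\frac{\T_2}{c^2z^2}\geq g-\frac1{24}-\frac43(j^2-jg+g^2)+\frac{(5-4g)j-g}6\,\mathsf a .
\]
For $g=\frac13$ this is at least $\frac7{24}-\frac7{27}>0$. For $g=\frac23$ it is at least $\frac58-\frac{13}{27}-\frac1{36}>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rig}]
By \eqref{eq:Tneg} and Lemmas \ref{lem:T1} and \ref{lem:T2}, we have $\T_2=0$ almost everywhere.

If $c>0$, this gives $z=0$, that is, $\nu=N$. So $1_E$ is independent of $\omega$ and nonincreasing in $r$, and $E$ is a centered ball. Its radius is $R$ by \eqref{eq:first}.

If $c=0$, it gives $A=A_0$. The eigenvalues of $A_0$ are $\coth R$ and $2\coth2R$, so by the Jacobi equation the map $\exp(-R\nu)$ has zero differential on $\Sigma$. Each component of $\Sigma$ therefore lies in a geodesic sphere of radius $R$. It is open and closed in that sphere minus $\mathcal S$, which is connected because $\dim\mathcal S<d-1$. So it fills the sphere up to a null set.
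\end{proof}

\subsection{Proof of the large volume lemma}\label{sec:large}
We may pass to a subsequence along which the quotient converges, and assume that it is at most $2$. Write $v_i=V(R_i)$, $\varepsilon_i=e^{-R_i}$ and $P_i=P(R_i)$, and let $\mu_i$ be the perimeter measure of $E_i$. The divergence theorem for $fN$ gives
\begin{equation}\label{eq:split}
P_f(E_i)-Qv_i=\int z\,d\mu_i+\int_{E_i}(H_0-n)f\,d\Haus^n .
\end{equation}
Both terms are nonnegative. By \eqref{eq:asym}, $b^2\leq2z$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bounds}
P_f(E_i)\leq CP_i,\qquad\int z\,d\mu_i\leq CP_i\varepsilon_i^2,\qquad\int b\,d\mu_i\leq CP_i\varepsilon_i .
\end{equation}

\emph{Step 1: the limit set.} Let $F_i\subset\R\times\Sph$ be the set $E_i$ in the coordinates $(y,\omega)$, where $y=r-R_i$. Locally uniformly in $y$, together with their derivatives,
\[
P(r)/P_i\to e^{Qy},\qquad\varepsilon_i\sinh r\to e^y/2 .
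\]
As measures,
\[
w\,\mu_i=-P(r)\,\partial_y1_{F_i},\qquad b\,\mu_i=\frac{P(r)}{\sinh r}|\nabla_H1_{F_i}| .
\]
By \eqref{eq:bounds} and Theorem \ref{thm:GN}(ii), a subsequence of $1_{F_i}$ converges in $L^1_{\rm loc}$ to some $1_F$. Since $|w|\leq z$ where $w<0$, the positive part of $\partial_y1_{F_i}$ tends to zero locally. Hence $F=\{y<\phi(\omega)\}$ for some $\phi:\Sph\to[-\infty,\infty]$.

For large $y_0$, Lemma \ref{lem:tail}, \eqref{eq:bounds} and $P_i\leq Ce^{QR_i}$ give
\[
V_f(E_i\setminus B_{R_i+y_0})\leq CP_ie^{-cy_0/n}.
\]
Also $V(R_i-y_0)\leq CP_ie^{-Qy_0}$. So no volume is lost in the limit, and $\int_Fe^{Qy}\,dy\,d\omega=\lim v_i/P_i=1/Q$. In other words,
\[
\int u^q\,d\omega=1,\qquad\text{where }u=e^{(Q-2)\phi/2},\quad q=\frac{2Q}{Q-2}.
\]
Since $c>0$, we have $2<q<2n/(n-2)$.

\emph{Step 2: the volume term.} By Fatou's lemma,
\begin{equation}\label{eq:pot}
\liminf\frac1{P_i\varepsilon_i^2}\int_{E_i}(H_0-n)f\,d\Haus^n\geq2p\int_Fe^{(Q-2)y}\,dy\,d\omega=\frac{2p}{Q-2}\int u^2\,d\omega .
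\end{equation}

\emph{Step 3: the boundary term.} Let $Z$ be a smooth horizontal field on $\Sph$, and let $\chi\in C_c^\infty(\R)$ with $0\leq\chi\leq1$. The field $W=\varepsilon_i\chi(y)e^{-Qy/2}Z/\sinh r$ on $M$ is orthogonal to $N$ and has length $\varepsilon_i\chi e^{-Qy/2}|Z|$. For large $i$, the vector $W+\sqrt{1-|W|^2}\,N$ is defined and has unit length. Therefore
\[
z\geq\bigl\langle W-\bigl(1-\sqrt{1-|W|^2}\bigr)N,\nu\bigr\rangle .
\]
Integrating and applying the divergence theorem, we obtain
\[
\liminf\frac1{P_i\varepsilon_i^2}\int z\,d\mu_i\geq\int_F\Bigl(2\chi e^{(Q-2)y/2}\dv_\Sph Z-\tfrac12(\chi^2)'|Z|^2\Bigr)dy\,d\omega .
\]
We have $\int_{-\infty}^\phi(\chi^2)'\,dy\leq1$. Letting $\chi\uparrow1$, we see that the left side is at least
\[
\frac4{Q-2}\int u\dv_\Sph Z\,d\omega-\frac12\int|Z|^2\,d\omega .
\]
The left side is finite and $Z$ is arbitrary. So $\nabla_Hu\in L^2$, and
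\begin{equation}\label{eq:kin}
\liminf\frac1{P_i\varepsilon_i^2}\int z\,d\mu_i\geq\frac8{(Q-2)^2}\int|\nabla_Hu|^2\,d\omega .
\end{equation}

Finally, $q-2=4/(Q-2)$. Combining \eqref{eq:asym}, \eqref{eq:split}, \eqref{eq:pot}, \eqref{eq:kin} and Theorem \ref{thm:FL} gives
\[
\liminf\frac{P_f(E_i)-Qv_i}{I_*(v_i)}\geq\frac{q-2}p\int|\nabla_Hu|^2\,d\omega+\int u^2\,d\omega\geq1 .
\]
This proves Lemma \ref{lem:large}.\qed

\section{The other rank one spaces}\label{sec:other}
The proof of Proposition \ref{prop:red} uses only that $\Delta r$ is decreasing and that the angular scale factors of the metric are increasing. It is therefore valid in every rank one symmetric space of non-compact type.

In $H^n_\R$ the main theorem of \cite{Silini} applies to $h(r)=c\sqrt{r^2+\epsilon^2}$, which converges uniformly to $c|r|$ as $\epsilon\to0$. Together with the classical case $c=0$, this shows that the inequality of Theorem \ref{thm:main} holds in $H^n_\R$ too, without smoothness or strict convexity.

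In $H^2_\C$, in $H^m_{\mathbb H}$ and in $H^2_{\mathbb O}$, the case $c=0$ is \cite{Kalaj}. What remains open there is the single family of densities $e^{cr}$, $c>0$. Our rigidity lemma does not cover these spaces. In $H^2_\C$ the constant $\gamma$ tends to $1$ as $R\to\infty$, so the coefficient of $|D_-|^2$ in $\T_2$ degenerates. In the quaternionic and octonionic cases we lack an analogue of Lemma \ref{lem:twist}, whose proof depends on a family of rotations that move every point of $\Sph$ with horizontal velocity.

\end{document}
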